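\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\mathcal{SL}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\s}{\sigma}
\newcommand{\Arf}{\mathrm{Arf}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}
\title[Finite type invariants of string links]{Finite Type String Link Invariants of Degree $<12$, and Concordance Invariants of All Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Goussarov--Habiro conjecture for $k\le 12$: two string links, with any number of components, are $C_k$-equivalent if and only if they share all finite type invariants of degree $<k$. This was known for $k\le5$. We also prove the concordance version of the conjecture for every $k$, answering a question of Meilhan and Yasuhara. The latter result rests on a construction of gropes in the $4$-ball, which shows in addition that the higher-order Arf invariants of Conant, Schneiderman and Teichner vanish.
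\end{abstract}
\maketitle

\section{Introduction}
A link invariant with values in an abelian group is of finite type, in the sense of Goussarov and Vassiliev, if it vanishes on the alternating sums defined by singular links with sufficiently many double points. To describe the information that such invariants carry, Goussarov \cite{G} and Habiro \cite{H} introduced the $C_k$-moves. A $C_1$-move is a crossing change, and a $C_k$-move is a local move on $k+1$ strands which no invariant of degree $<k$ detects. They proved that, conversely, two knots sharing all invariants of degree $<k$ are related by $C_k$-moves. This fails for links, but it is expected to hold for string links.

\begin{conjecture}[Goussarov--Habiro; see {\cite[Conj.~6.13]{H}}]
Two $n$-string links are $C_k$-equivalent if and only if they share all finite type invariants of degree $<k$.
\end{conjecture}

After work on the cases $k\le4$ in \cite{MN,Me,Ma}, Meilhan and Yasuhara proved the conjecture for $k\le5$, by means of an explicit list of integer-valued invariants \cite{MY}. To our knowledge this is the best range known for general $n$. In \cite{MY2} they studied when string links modulo $C_k$-moves form an abelian group, in which case the argument for knots applies. Massuyeau \cite{Ma} identified the conjecture with a case of the dimension subgroup problem and deduced that it holds up to torsion; see \cite{Du} for recent work on the rational theory. The dimension subgroup problem has a negative answer in general \cite{Ri}, so some topological input is needed.

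In this paper we prove the conjecture for $k\le12$. We show that the absence of torsion in degrees $<m$ implies the conjecture for $k\le 2m+2$, and the results of \cite{MY} allow us to take $m=5$. The last value $k=2m+2$ uses the action of the mirror image. We do not settle the conjecture for $k\ge13$.

For concordance we obtain a complete answer. The equivalence relation generated by $C_k$-moves and concordance is called $C_k$-concordance. It is asked in \cite[\S5.1]{MY} whether finite type concordance invariants of degree $<k$ classify string links up to $C_k$-concordance. This was proved for $k\le6$ in \cite{MY}, and for $2$-string links and $k\le8$ in \cite{MY2}. We prove it for all $n$ and $k$. For even $k\ge4$, the Milnor invariants of length $\le k$ and the Arf invariants of the components form a complete set of invariants.

Conant, Schneiderman and Teichner \cite{CST1,CST2,CST3} characterized the links which are $C_k$-concordant to the unlink by the vanishing of Milnor invariants, Sato--Levine invariants, and a sequence of higher-order Arf invariants $\Arf_r$. The invariant $\Arf_1$ is the classical one, and they conjectured that all the others are nontrivial as well \cite[Conj.~1.17]{CST1}. Our proof shows that $\Arf_r=0$ for every $r\ge2$.

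The paper is organized as follows. Section~\ref{statements} recalls the definitions and states the results on $C_k$-equivalence. Section~\ref{algebra} contains the algebraic lemmas, and Section~\ref{proofs} the proofs of these results. Section~\ref{conc} treats concordance, and Section~\ref{arf} the higher-order Arf invariants.

\section{Statements of the main results}\label{statements}
\subsection{Preliminaries}
\subsubsection{String links}
Fix $n$ points on a diameter of the disk $D^2$. Let $\SL(n)$ be the monoid, under stacking, of isotopy classes of $n$-string links in $D^2\times I$ with these endpoints. Its unit is $\1_n$, and the closure of $\s$ is denoted by $\hat\s$. A $C_k$-move is a surgery along a simple tree clasper of degree $k$, or $C_k$-tree \cite{H}. Let $\SL_i(n)$ be the set of string links that are $C_i$-equivalent to $\1_n$.

An \emph{N-series} of a group $G$ is a chain of subgroups $G=G_1\supset G_2\supset\cdots$ with $[G_i,G_j]\subset G_{i+j}$. By \cite[Thm.~5.4]{H}, $\SL(n)/C_N$ is a finitely generated nilpotent group, and the images of the $\SL_i(n)$ form an N-series of it.

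\subsubsection{Finite type invariants}
Let $J_k\subset\Z\SL(n)$ be the ideal spanned by the alternating sums of resolutions of singular string links with $k$ double points. An invariant has \emph{degree $<k$} if its linear extension vanishes on $J_k$. Values in any abelian group are allowed, so $\s$ and $\s'$ share all invariants of degree $<k$ exactly when $\s-\s'\in J_k$.

Let $J_{i,1}\subset J_i$ be spanned by the differences of $C_i$-equivalent string links. Habiro proved \cite[Prop.~6.10]{H} that
\begin{equation}\label{habiro}
J_k=\sum_{l\ge1}\ \sum_{k_1+\cdots+k_l=k}J_{k_1,1}\cdots J_{k_l,1}.
\end{equation}
We use the known cases of the conjecture in the following form.

\begin{theorem}[\cite{MN,Me} and {\cite[\S2]{MY}}]\label{known}
For $k\le5$, two $n$-string links which share all integer-valued finite type invariants of degree $<k$ are $C_k$-equivalent.
\end{theorem}

\subsubsection{Milnor invariants}\label{milnor}
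Write $\gamma_i\pi$ for the lower central series of a group $\pi$, and let $F$ be the free group of rank $n$. The Artin representation
\[\theta_i:\SL(n)\longrightarrow\Aut(F/\gamma_{i+1}F)\]
is a monoid homomorphism. It is determined by the Milnor invariants of length $\le i$, and $\theta_i(\s)=1$ if and only if these all vanish on $\s$ \cite{HL}. Milnor invariants of length $\le i$ are concordance invariants, have degree $<i$, and are unchanged by $C_i$-moves; see \cite[\S2.1.4, \S5.1]{MY} for references.

\subsection{Invariants of degree $<12$ for string links}
\begin{theorem}\label{main}
Let $n\ge1$, $k\le12$ and $\s,\s'\in\SL(n)$. The following assertions are equivalent:
\begin{enumerate}
\item $\s$ and $\s'$ are $C_k$-equivalent,
\item $\s$ and $\s'$ share all finite type invariants of degree $<k$.
\end{enumerate}
For $13\le k\le15$, assertion $(2)$ implies that $\s$ and $\s'$ differ by an element of order at most $2$ in $\SL(n)/C_k$.
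\end{theorem}

This is the case $m=5$ of the next statement.

\begin{theorem}\label{doubling}
Let $n\ge1$ and $m\ge2$, and suppose that $\SL_i(n)/C_{i+1}$ is torsion-free for all $i<m$. Let $\s,\s'\in\SL(n)$ share all finite type invariants of degree $<k$.
\begin{enumerate}
\item If $k\le2m+2$, then $\s$ and $\s'$ are $C_k$-equivalent.
\item If $k\le3m$, then they differ by an element of order at most $2$ in $\SL(n)/C_k$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $k\ge6$ we do not list a complete set of invariants, and we do not claim that the Kontsevich integral suffices. Our proof allows invariants with values in $\Q/\Z$.
\end{remark}

\section{N-series and dimension subgroups}\label{algebra}
Let $G$ be a group with an N-series. Let $I_0(G)=\Z G$, and for $k\ge1$ let $I_k(G)$ be the ideal spanned by the products
\[(g_1-1)\cdots(g_r-1),\qquad g_s\in G_{i_s},\quad i_1+\cdots+i_r\ge k.\]
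The $k$th \emph{dimension subgroup} is $D_k(G)=G\cap(1+I_k(G))$. It contains $G_k$. Subgroups and quotients of $G$ carry the induced N-series.

If $G$ is a quotient of $\SL(n)/C_N$, then \eqref{habiro} shows that $J_k$ maps into $I_k(G)$. Hence
\begin{equation}\label{reduction}
\SL(n)\longrightarrow\Z G/I_k(G)\quad\text{is an invariant of degree }<k.
\end{equation}
So the conjecture holds for $k$ if $D_k(\SL(n)/C_k)=1$. This reduction is due to Massuyeau \cite{Ma}.

The first two subsections adapt to N-series methods which are classical for the lower central series; see \cite{Pa}.

\subsection{Removing the torsion-free layers}
\begin{lemma}\label{split}
Suppose that $G=H\rtimes Q$ and $G_i=H_iQ_i$ for all $i$. Then $D_k(G)\cap H=D_k(H)$.
\end{lemma}
\begin{proof}
Let $G$ act on $\Z H$ by $(hq)*x=hqxq^{-1}$. If $h\in H_i$, then $(h-1)*I_j(H)\subset I_{i+j}(H)$. If $q\in Q_i$ and $h\in H_j$, then
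\[qhq^{-1}-h=([q,h]-1)h\in I_{i+j}(H),\]
and applying this to one factor of a product at a time gives $(q-1)*I_j(H)\subset I_{i+j}(H)$. Since $hq-1=(h-1)q+(q-1)$, we get $I_k(G)*1\subset I_k(H)$. Finally, $(h-1)*1=h-1$ for $h\in H$.
\end{proof}

\begin{lemma}\label{peel}
Suppose that $G_i/G_{i+1}$ is free abelian of finite rank for $i<m$. Then $D_k(G)=D_k(G_m)$ for all $k\ge m$.
\end{lemma}
\begin{proof}
We use induction on the sum of the ranks. If it is zero, then $G=G_m$. Otherwise $G=G_d\ne G_{d+1}$ for some $d<m$. Choose an epimorphism from $G$ to an infinite cyclic group $\langle t\rangle$ which kills $G_{d+1}$, and let $H$ be its kernel. Then $G=H\rtimes\langle t\rangle$ is a splitting as in Lemma~\ref{split}.

Since $k>d$, the map $\Z G\to\Z[t^{\pm1}]$ sends $I_k(G)$ into the ideal generated by $(t-1)^2$. This ideal contains $t^a-1$ only for $a=0$, so $D_k(G)\subset H$. Thus $D_k(G)=D_k(H)$, and the induction hypothesis applies to $H$, for which $H_m=G_m$.
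\end{proof}

\subsection{Groups of class two}
In this subsection $K$ is a group with an N-series such that
\[K=K_m,\qquad K_k=1,\qquad k\le 3m.\]
The projection to the abelian group $K/K_{2m}$ extends linearly to a map that kills $I_k(K)$. Hence
\begin{equation}\label{abelian}
D_k(K)\subset K_{2m},
\end{equation}
and in particular $D_k(K)=1$ if $k\le2m$.

Assume now that $k>2m$. The subgroup $K_{2m}$ is central, and $A=K/K_{k-m}$ is abelian. Let $A_i$ be the image of $K_i$ in $A$. A homomorphism $\chi:K_{2m}\to\Q/\Z$ defines an alternating bilinear form $\omega_\chi(x,y)=\chi([x,y])$ on $A$, which vanishes on $A_i\times A_j$ when $i+j\ge k$.

\begin{lemma}\label{classtwo}
Suppose that $\omega_\chi(x,y)=b(x,y)-b(y,x)$ for a bilinear form $b:A\times A\to\Q/\Z$ which vanishes on $A_i\times A_j$ when $i+j\ge k$. Then $\chi$ vanishes on $D_k(K)$.
\end{lemma}
\begin{proof}
Make $E=K\times\Q/\Z$ a group by $(x,s)(y,t)=(xy,\,s+t-b(x,y))$. The commutator of $(x,s)$ and $(y,t)$ is $([x,y],-\chi([x,y]))$. So $N=\{(z,-\chi(z)):z\in K_{2m}\}$ is a subgroup containing all commutators, and $\Q/\Z$ embeds in the abelian group $E/N$. As $\Q/\Z$ is divisible, there is a retraction $r:E/N\to\Q/\Z$. The function $f(x)=r(x,0)$ agrees with $\chi$ on $K_{2m}$ and satisfies
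\[f(xy)=f(x)+f(y)+b(x,y).\]
Extend $f$ linearly. Then $f((x-1)(y-1)u)=b(x,y)$ for all $x,y,u\in K$. So $f$ kills the generators of $I_k(K)$ with three or more factors. It kills those with two factors by the assumption on $b$, and those with one factor are zero. Therefore $\chi(g)=f(g-1)=0$ for $g\in D_k(K)$.
\end{proof}

\subsection{Polarizing an alternating form}
The next lemma will provide the form $b$. Step~1 of its proof parallels the classical description of the fourth dimension subgroup \cite{Ta}.

\begin{lemma}\label{polar}
Let $A$ be a finitely generated abelian group and $B$ a subgroup. Suppose that there is a homomorphism $h:A\to B$ with $h(y)=2y$ for all $y\in B$. Let $\omega:A\times A\to\Q/\Z$ be an alternating bilinear form vanishing on $B\times B$. Then $\omega(x,y)=b(x,y)-b(y,x)$ for some bilinear form $b$ vanishing on $B\times B$.
\end{lemma}
\begin{proof}
Write $A/B$ as a direct sum of cyclic groups of infinite or prime power order, and lift their generators to $x_i\in A$. If a summand has odd order $e$, then $2ex_i=e\,h(x_i)$ shows that $ex_i\in eB$, so the lift can be chosen with $ex_i=0$. Thus each summand of odd or infinite order gives a splitting $A=A'\oplus\langle x_i\rangle$ with $B\subset A'$. A solution on $A'$ extends to $A$ by setting $b(a,x_i)=\omega(a,x_i)$ and $b(x_i,a)=b(x_i,x_i)=0$ for $a\in A'$.

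We may therefore assume that the orders $e_i$ of the summands are powers of $2$. Put
\[y_i=e_ix_i\in B,\qquad \omega_{ij}=\omega(x_i,x_j),\qquad e_{ij}=\max(e_i,e_j).\]

\emph{Step 1: reduction to a matrix problem.}
Let $E$ be the quotient of $A\otimes A$ by the image of $B\otimes B$. Define $\iota:\Lambda^2A\to E$ by $\iota(x\wedge y)=x\otimes y-y\otimes x$. Since $\Q/\Z$ is divisible, it suffices to show that $\omega$ vanishes on $\ker\iota$.

Let $X$ be the free abelian group on the $x_i$. Then $E$ is the quotient of $(X\otimes X)\oplus(X\otimes B)\oplus(B\otimes X)$ by the relators
\[(e_ix_i-y_i)\otimes x_j,\qquad x_i\otimes(e_jx_j-y_j),\qquad e_ix_i\otimes B,\qquad B\otimes e_ix_i.\]
Let $z\in\ker\iota$. Modulo $B\wedge B$ we can write $z=\sum_{i<j}c_{ij}\,x_i\wedge x_j+\sum_ix_i\wedge v_i$, with $(c_{ij})$ skew-symmetric and $v_i\in B$. Express $\iota(z)$ as a combination of relators, with coefficients $p_{ij}$ and $q_{ij}$ on the first two families. This gives
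\[c_{ij}=e_ip_{ij}+e_jq_{ij},\qquad v_i\equiv-\sum_jq_{ij}y_j\equiv\sum_jp_{ji}y_j\pmod{e_iB}.\]
Call a skew-symmetric integer matrix $C$ \emph{admissible} if $e_j$ divides $C_{ij}$ and
\[\rho_i:=\sum_jC_{ij}x_j\in e_iB\]
for all $i,j$. The equations above show that $C_{ij}=-e_j(p_{ji}+q_{ij})$ is admissible. Since $\omega(x_i,e_iB)=\omega(y_i,B)=0$, they also give
\[\omega(z)=\sum_{i<j}(c_{ij}-e_jq_{ij}+e_iq_{ji})\,\omega_{ij}=\sum_{i<j}C_{ij}\,\omega_{ij}=:w(C).\]
It remains to prove that $w(C)=0$ for every admissible $C$.

\emph{Step 2: reduction modulo $2$.}
If $e_j\le e_i$, then
\[2e_i\omega_{ij}=\omega(e_ih(x_i),x_j)=\omega(h(x_i),e_ix_j)=0.\]
So $e_{ij}\omega_{ij}=\xi_{ij}/2$ for some $\xi_{ij}\in\Z/2$. Let $a_{ij}\in\Z/2$ be the class of the integer $C_{ij}/e_{ij}$. The matrices $(a_{ij})$ and $(\xi_{ij})$ are symmetric with zero diagonal, and
\[w(C)=\tfrac12\sum_{i<j}a_{ij}\xi_{ij}.\]

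Suppose that $e_r=e_s=e$ and $C_{rs}=eu$ with $u$ odd. Define
\[C'_{ij}=uC_{ij}-(C_{ri}C_{sj}-C_{si}C_{rj})/e.\]
This matrix is admissible, because its $i$th row gives $u\rho_i-(C_{ri}/e)\rho_s+(C_{si}/e)\rho_r\in e_iB$. Its rows $r$ and $s$ vanish, and so do the rows that vanished in $C$. Write $\rho_s=e\beta$ with $\beta\in B$. Then $w(C')=u\,w(C)-\omega(\rho_r,\beta)=w(C)$. Repeating this operation, we may assume that
\begin{equation}\label{nodiag}
a_{ij}=0\quad\text{whenever }e_i=e_j.
\end{equation}

\emph{Step 3: a trace computation.}
Since $\rho_i\in e_iB$ and $e_{il}x_l\in B$, we have $\omega(\rho_i,(e_{il}/e_i)x_l)=0$. This reads
\[\sum_ja_{ij}\,\xi_{jl}\,\frac{e_{ij}\,e_{il}}{e_i\,e_{jl}}=0\quad\text{in }\Z/2.\]
The fraction equals $1$ if $e_i$ lies weakly between $e_j$ and $e_l$, and it is an even integer otherwise. With \eqref{nodiag} we obtain
\begin{equation}\label{three}
\begin{aligned}
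\textstyle\sum_{j:\,e_j>e_i}a_{ij}\xi_{jl}&=0&&\text{if }e_l<e_i,\\
\textstyle\sum_{j:\,e_j<e_i}a_{ij}\xi_{jl}&=0&&\text{if }e_l>e_i,\\
\textstyle\sum_{j}a_{ij}\xi_{jl}&=0&&\text{if }e_l=e_i.
\end{aligned}
\end{equation}
Define matrices over $\Z/2$ by $U_{ij}=a_{ij}$ if $e_i<e_j$ and $V_{ij}=\xi_{ij}$ if $e_i>e_j$, all other entries being zero. Let $W_e$ be the span of the basis vectors with $e_i\le e$, so that $UW_e\subset W_{e/2}$. The first two lines of \eqref{three} say that $UV$ and $VU$ preserve every $W_e$. The third says that the matrices they induce on $W_e/W_{e/2}$ are transposes of each other.

We claim that $UV$ is nilpotent on each $W_e$, and argue by induction, starting from $W_1=0$. If $(UV)^N$ vanishes on $W_{e/2}$, then $(VU)^{N+1}=V(UV)^NU$ vanishes on $W_e$. So $VU$ is nilpotent on $W_e/W_{e/2}$, hence so is $UV$, and the claim follows. Finally, $\sum_{i<j}a_{ij}\xi_{ij}=\mathrm{tr}(UV)=0$.
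\end{proof}

\subsection{Comparing two N-series}
The last lemma is needed only in Section~\ref{conc}.

\begin{lemma}\label{shift}
Let $G$ have a second N-series $(M_i)$ such that $G_i\subset M_i$, each $M_i/M_{i+1}$ is free abelian of finite rank, and $M_{k+1}=1$. Then the dimension subgroup defined by $(G_i)$ satisfies $D_k(G)=G_k$.
\end{lemma}
\begin{proof}
Let $\mathfrak m=\bigoplus M_i/M_{i+1}$ be the graded Lie ring of $(M_i)$. The images of the maps $G_i\to M_i/M_{i+1}$ form a graded subring $\mathfrak g$. Let $\bar I_i\subset\Q G$ be the ideals defined by $(M_i)$. By Quillen's theorem \cite{Q}, extended to N-series in \cite[\S5]{Ma}, the assignment $x\mapsto x-1$ induces an isomorphism of graded algebras
\[U(\mathfrak m\otimes\Q)\cong\bigoplus_i\bar I_i/\bar I_{i+1}.\]

Let $g\in D_k(G)$. Then $g-1\in\bar I_k$, so $g\in M_k$, because $\mathfrak m$ embeds in $U(\mathfrak m\otimes\Q)$. Moreover, the class $\bar g\in\mathfrak m_k$ is an integer combination of products of elements of $\mathfrak g$. It is therefore an integer combination of ordered monomials in a $\Z$-basis of $\mathfrak g$. Extend this basis to a basis of $\mathfrak m\otimes\Q$. By the Poincar\'e--Birkhoff--Witt theorem, only monomials of length one can occur. So $\bar g\in\mathfrak g_k$, which means that $g\in G_k$.
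\end{proof}

\section{Proofs of the main results}\label{proofs}
\subsection{Proof of Theorem \ref{doubling}}
Let $G=\SL(n)/C_k$ with $k\le3m$. By \eqref{reduction}, $\s$ and $\s'$ differ by an element of $D_k(G)$. If $k\le m$, Lemma~\ref{peel}, applied with $k$ in place of $m$, gives $D_k(G)=1$. If $k>m$, it gives $D_k(G)=D_k(K)$, where $K=G_m$. By \eqref{abelian} we may assume that $k>2m$. Recall that homomorphisms to $\Q/\Z$ separate the elements of the abelian group $K_{2m}$.

\subsubsection{Assertion (2)}
For every $\chi:K_{2m}\to\Q/\Z$, Lemma~\ref{classtwo} applies to $2\chi$ with $b=\omega_\chi$. So every element of $D_k(K)$ has order at most $2$.

\subsubsection{The case $k=2m+1$}
Here $A=G_m/G_{m+1}$, and the vanishing condition of Lemma~\ref{classtwo} is empty. Lemma~\ref{polar}, with $B=0$, provides a form $b$ for every $\chi$. Thus $D_k(K)=1$, and assertion (1) is proved for all $k\le2m+1$.

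\subsubsection{The case $k=2m+2$}
Here $A=G_m/G_{m+2}$, and $b$ is required to vanish on $B\times B$, where $B=G_{m+1}/G_{m+2}$. By Lemmas~\ref{classtwo} and \ref{polar}, it suffices to find a homomorphism $h:A\to B$ which is multiplication by $2$ on $B$.

Reflection of $D^2$ in the diameter through the marked points induces an automorphism $\phi$ of $\SL(n)$, which exchanges positive and negative crossings. A singular string link and its reflection have the same chord diagram, so they are related by crossing changes. Hence $\phi$ preserves $J_i$ and acts on $J_i/J_{i+1}$ by $(-1)^i$.

Since $m+2\le2m+1$, we already know that invariants of degree $<i$ characterize $C_i$-equivalence for $i\le m+2$. So $\phi$ induces an automorphism of $A$ preserving $B$. Let $i\in\{m,m+1\}$ and $\tau\in\SL_i(n)$. If $i$ is even, then $\phi(\tau)\equiv\tau$ modulo $J_{i+1}$. If $i$ is odd, then
\[\phi(\tau)\tau-\1_n\equiv(\phi(\tau)-\1_n)+(\tau-\1_n)\equiv0\pmod{J_{i+1}}.\]
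In both cases $\phi$ acts on $G_i/G_{i+1}$ by $(-1)^i$. It follows that $h=\mathrm{id}-(-1)^m\phi$ maps $A$ into $B$ and equals $2$ on $B$. \qed

\subsection{Proof of Theorem \ref{main}}
The implication $(1)\Rightarrow(2)$ holds because $J_{k,1}\subset J_k$. For the rest, we check the hypothesis of Theorem~\ref{doubling} with $m=5$. Let $i\le4$ and $\tau\in\SL_i(n)$, and suppose that $\tau^r\in\SL_{i+1}(n)$ for some $r\ge1$. Since $\tau-\1_n\in J_i$, we have
\[r(\tau-\1_n)\equiv\tau^r-\1_n\equiv0\pmod{J_{i+1}}.\]
So $\tau$ and $\1_n$ share all integer-valued invariants of degree $\le i$, and $\tau\in\SL_{i+1}(n)$ by Theorem~\ref{known}. \qed

\section{Finite type concordance invariants}\label{conc}
From now on we work in the smooth category, and all surfaces are compact and oriented.

\subsection{$C_k$-concordance}
Two (string) links are \emph{$C_k$-concordant} if they are related by a sequence of $C_k$-moves and concordances \cite{MY}. The Arf invariant of a component of a string link is that of its closure. It is an additive concordance invariant of degree $2$.

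\begin{theorem}\label{cmain}
Let $n,k\ge1$ and $\s,\s'\in\SL(n)$. The following assertions are equivalent:
\begin{enumerate}
\item $\s$ and $\s'$ are $C_k$-concordant,
\item $\s$ and $\s'$ share all finite type concordance invariants of degree $<k$.
\end{enumerate}
If $k\ge4$ is even, they are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{2}
\item $\s$ and $\s'$ share all Milnor invariants of length $\le k$ and the Arf invariants of all components.
\end{enumerate}
\end{theorem}

In particular, for odd $k\ge3$ the $C_k$-concordance class is determined by the Arf invariants and the Milnor invariants of length $\le k+1$.

\subsection{Gropes}
Let $P$ be a surface embedded in $B^4$, and let $\lambda$ be a simple closed curve in its interior. A \emph{membrane} on $\lambda$ is a connected, generically immersed surface $Y$ with $\partial Y=\lambda$, which is normal to $P$ along $\lambda$. Its \emph{twisting} $e(Y)\in\Z$ is the obstruction to extending the normal field of $\lambda$ in $P$ to a nowhere zero normal field of $Y$. The membrane is \emph{framed} if $e(Y)=0$. Two local moves change the twisting \cite[\S1.3]{FQ}:
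\begin{itemize}
\item an \emph{interior twist} changes $e(Y)$ by $\pm2$ and creates one double point of $Y$;
\item a \emph{boundary twist} changes $e(Y)$ by $\pm1$ and creates one intersection between $P$ and the interior of $Y$.
\end{itemize}

A \emph{basis} of a surface means a symplectic basis of simple closed curves, disjoint except that dual curves meet once. A \emph{grope} of class $1$ is a circle. A grope of class $c\ge2$ is a connected surface with one boundary circle, with gropes attached along the curves of a basis so that the classes on each dual pair add up to $c$. (A disk counts as a grope of every class; one may add trivial handles to avoid this case.) A grope embedded in $B^4$ is \emph{framed} if each surface above the bottom one is a framed membrane.

We use three known results.

\smallskip
\noindent\textbf{(A)} (Igusa--Orr \cite{IO}.) If the Milnor invariants of length $\le2j$ of a link $L$ vanish, then $L$ is \emph{$j$-slice}. That is, its components bound disjoint connected surfaces $\Sigma_i\subset B^4$, with trivialized normal bundles, such that the push-off of every loop in $\Sigma=\bigcup\Sigma_i$ lies in $\gamma_j\pi_1(B^4\setminus\Sigma)$.

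\smallskip
\noindent\textbf{(B)} (Rochlin's quadratic form; see \cite{FK}.) Let $P\subset B^4$ be a connected surface bounded by a knot. For a membrane $Y$ on $\lambda\subset P$, set
\[q(\lambda)=e(Y)+\#(\mathrm{int}\,Y\cap P)\bmod2.\]
This defines a quadratic refinement of the intersection form on $H_1(P;\Z/2)$, and its Arf invariant is the Arf invariant of the knot.

\smallskip
\noindent\textbf{(C)} If the components of a link bound disjoint framed gropes of class $k$ in $B^4$, then the link bounds a framed Whitney tower of order $k-1$ (Schneiderman \cite{S2}). A link bounding such a tower is $C_k$-concordant to the unlink (Conant--Schneiderman--Teichner \cite[Cor.~2]{CST3}).

\subsection{Constructing gropes}
The following theorem is the geometric core of this section. For knots it is due to Schneiderman \cite{S1}. The tools in the proof, transverse tori and the Norman trick, are standard \cite{No,FQ}. The point is that the twisting causes an obstruction only on the bottom surfaces, where a change of basis removes it.

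\begin{theorem}\label{gropes}
Let $j\ge2$. Let $L$ be a link whose Milnor invariants of length $\le2j$ vanish and whose components have Arf invariant zero. Then the components of $L$ bound disjoint framed gropes of class $2j$ in $B^4$.
\end{theorem}
\begin{proof}
Take $\Sigma$ as in (A), and put $\pi=\pi_1(B^4\setminus\Sigma)$. A curve on $\Sigma$ represents a conjugacy class in $\pi$ through its push-off.

By (B), the form $q$ of each $\Sigma_i$ has Arf invariant zero. So it vanishes on some symplectic basis of $H_1(\Sigma_i;\Z/2)$. The mapping class group maps onto the symplectic group over $\Z/2$, so this basis is represented by a basis of curves. We fix these bases. Every basis curve $\lambda$ of $\Sigma$ then satisfies
\begin{equation}\label{bottom}
q(\lambda)=0\qquad\text{and}\qquad\lambda\in\gamma_j\pi,
\end{equation}
the second property because (A) applies to all loops.

We construct embedded surfaces $\Sigma^1=\Sigma,\Sigma^2,\dots,\Sigma^j$, each with a basis in which some curves are \emph{marked}, such that:
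\begin{enumerate}
\item[(i)] all basis curves of $\Sigma^1$ are marked, and for $t\ge2$ exactly one curve in each dual pair of $\Sigma^t$ is marked;
\item[(ii)] $\Sigma^{t+1}$ consists of one framed membrane on each marked curve of $\Sigma^t$, and the interior of each membrane is embedded and disjoint from all the other surfaces;
\item[(iii)] the marked curves of $\Sigma^t$ lie in $\gamma_{j-t+1}\pi$.
\end{enumerate}
This will prove the theorem. Indeed, by (i) and (ii), each component of $\Sigma^t$ with $t\ge2$ is the bottom of a grope of class $j-t+2$. So each basis curve of $\Sigma$ bounds a grope of class $j$, and the total class is $2j$.

Suppose that $\Sigma^1,\dots,\Sigma^s$ have been constructed, with $1\le s<j$.

\smallskip
\emph{Step 1: immersed framed membranes.}
A marked curve $\lambda$ of $\Sigma^s$ lies in $[\gamma_{j-s}\pi,\pi]$. So it bounds a membrane $Y_\lambda$ whose interior misses $\Sigma$, and which has a basis with one curve of each dual pair in $\gamma_{j-s}\pi$. We mark these curves. When $s=1$, the membranes on two dual curves are taken to leave $\Sigma$ in opposite normal directions.

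If $s=1$, then $e(Y_\lambda)$ is even by \eqref{bottom} and (B), and we make it zero by interior twists. If $s\ge2$, we make it zero by boundary twists. These create intersections with $\Sigma^s$, but none with $\Sigma$.

By general position, the remaining singularities are finitely many transverse double points, away from all basis curves. At each of them, one sheet lies in some $Y_\lambda$. The other sheet lies in a membrane $Z$, which is either one of the $Y_{\lambda'}$ or a component of $\Sigma^2,\dots,\Sigma^s$.

\smallskip
\emph{Step 2: transverse tori.}
Each such membrane $Z$ is attached along a basis curve $\alpha$ of an embedded surface $P$ of the preceding stage. Let $\delta\subset P$ be a parallel copy of the curve dual to $\alpha$, avoiding the double points. It meets $\alpha$ once and misses the other basis curves. Let $T_Z(r)$ be the restriction to $\delta$ of the normal circle bundle of $P$ of radius $r$.

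This is an embedded torus with trivial normal bundle. For small $r$, it meets the union of all the surfaces in a single transverse point, which lies in the collar of $Z$. Tori with distinct small radii are disjoint.

The torus $T_Z(r)$ has a basis consisting of a fibre and a push-off of $\delta$. One of these two curves lies in $\gamma_j\pi$, and we mark it:
\begin{itemize}
\item if $P\subset\Sigma$, the push-off of $\delta$ lies in $\gamma_j\pi$ by (A);
\item if $P\not\subset\Sigma$, the fibre bounds a normal disk of $P$, which misses $\Sigma$, so the fibre is trivial in $\pi$.
\end{itemize}

\smallskip
\emph{Step 3: removing the double points.}
For each double point $p$, fix the roles of its sheets $Y_\lambda$ and $Z$. Choose a torus $T_p=T_Z(r_p)$, with all the radii $r_p$ small and distinct. Join $p$ to the point $T_p\cap Z$ by an embedded arc in the interior of $Z$. The complement of a basis in $Z$ is connected. So the arcs can be chosen pairwise disjoint, and with interiors avoiding the basis curves, the double points and the tori.

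Remove a small disk around $p$ from the sheet $Y_\lambda$, and a small disk around $T_p\cap Z$ from $T_p$. Join the two boundary circles by the normal circle bundle of $Z$ along the arc, with a radius small enough to miss everything else. This removes $p$ and creates no new intersection.

After doing this for all $p$, each $Y_\lambda$ has been replaced by an embedded connected sum of $Y_\lambda$ with tori. It is still framed, since the tori have normal Euler number zero. As a basis we take the old basis together with those of the tori, chosen away from the removed disks. Each dual pair has one marked curve, which lies in $\gamma_{j-s}\pi$. The new membranes form $\Sigma^{s+1}$ and satisfy (i)--(iii).
\end{proof}

\subsection{From links to string links}
Result (C) concerns links, so we need the following lemma. For a general comparison of link and string link concordance, see \cite{HL}.

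\begin{lemma}\label{closure}
If $\hat\s$ is $C_k$-concordant to the unlink, then $\s$ is $C_k$-concordant to $\1_n$.
\end{lemma}
\begin{proof}
Slice disks for $\hat\s$ in $B^4=(D^2\times I)\times I$ form a concordance from $\s$ to $\1_n$. By induction on the number of $C_k$-moves, it therefore suffices to prove the following. If $\hat\s$ is concordant to $L$ and $T$ is a $C_k$-tree for $L$, then $\s$ is $C_k$-concordant to a string link whose closure is concordant to $L_T$.

Write $S^3=(D^2\times I)\cup V$, where the ball $V$ contains the closing arcs. It is a regular neighbourhood of a star-shaped tree with one endpoint on each component. So a ball disjoint from the link, bands attached to the link, or a $C_k$-tree can be moved off $V$ by an isotopy preserving the link.

Put the concordance in normal form \cite{KSS}, with minima, fusion bands, fission bands and maxima occurring in this order. Its middle level $L'$ is an $n$-component link. It is a fusion of $\hat\s\sqcup O_1$ and also a fusion of $L\sqcup O_2$, where $O_1$ and $O_2$ are split unlinks. Move a ball containing $O_1$, and the first set of bands, off $V$. This exhibits $L'$ as the closure of a string link $\tau$ concordant to $\s$.

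By general position, $T$ misses a ball containing $O_2$ and the second set of bands. Then $T$ is a $C_k$-tree for $L'$, and $L'_T$ is a fusion of $L_T\sqcup O_2$, hence is concordant to $L_T$. After moving $T$ off $V$, the string link $\tau_T$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{cmain}}
The implication $(1)\Rightarrow(2)$ is clear. For $k\le2$, the converse follows from the classification of $C_2$-equivalence by linking numbers \cite{MN}.

\subsubsection{The case of even $k\ge4$}
The invariants in (3) are concordance invariants of degree $<k$, so $(2)\Rightarrow(3)$. Assume (3), and let $\tau$ be the product of $\s$ with a concordance inverse of $\s'$. Then $\theta_k(\tau)=1$, so the Milnor invariants of length $\le k$ of $\hat\tau$ vanish. Its components have Arf invariant zero. By Theorem~\ref{gropes} and (C), $\hat\tau$ is $C_k$-concordant to the unlink. By Lemma~\ref{closure}, $\tau$ is $C_k$-concordant to $\1_n$, which gives (1).

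\subsubsection{The case of odd $k\ge3$}
Let $G\subset\Aut(F/\gamma_{k+2}F)$ be the image of $\theta_{k+1}$. It is a quotient of $\SL(n)/C_{k+1}$, with the induced N-series $(G_i)$. For $i\le k+1$, let $M_i$ consist of the elements of $G$ acting trivially on $F/\gamma_{i+1}F$. This is the Andreadakis--Johnson N-series. We have $G_i\subset M_i$ by \S\ref{milnor}, and $M_{k+1}=1$. For $i\le k$, the quotient $M_i/M_{i+1}$ embeds in the free abelian group $\mathrm{Hom}(F/\gamma_2F,\gamma_{i+1}F/\gamma_{i+2}F)$. So Lemma~\ref{shift} gives $D_k(G)=G_k$.

For this group $G$, the invariant \eqref{reduction} is a concordance invariant. Hence (2) implies that $\theta_{k+1}(\s)=\theta_{k+1}(\tau\s')$ for some $\tau\in\SL_k(n)$. Since $k\ge3$, the components of $\s$, $\s'$ and $\tau\s'$ have the same Arf invariants. The argument of the even case now shows that $\s$ is $C_{k+1}$-concordant to $\tau\s'$. The latter is $C_k$-equivalent to $\s'$, which gives (1). \qed

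\section{Higher-order Arf invariants}\label{arf}
Let $\mathsf W^\infty_d$ be the group of links bounding twisted Whitney towers of order $d$, modulo twisted Whitney tower concordance of order $d+1$ \cite{CST1}. For such links the Milnor invariants of length $\le d+1$ vanish, and those of length $d+2$ define an epimorphism $\mu_d:\mathsf W^\infty_d\to\mathsf D_d$ onto a free abelian group. It is an isomorphism unless $d=4r-2$. The invariant $\Arf_r$ is defined on the kernel of $\mu_{4r-2}$, and is by construction an isomorphism onto its target \cite{CST1,CST2}.

\begin{corollary}
For every $r\ge2$ and any number of components, $\mu_{4r-2}$ is an isomorphism. Hence $\Arf_r=0$ for $r\ge2$, and \cite[Conj.~1.17]{CST1} is false.
\end{corollary}
\begin{proof}
Let $L$ represent an element of the kernel of $\mu_{4r-2}$. Its Milnor invariants of length $\le4r$ vanish. It bounds a twisted Whitney tower of order at least $3$, so its components have Arf invariant zero \cite[Lem.~10]{CST2}. By Theorem~\ref{gropes} with $j=2r$ and (C), $L$ bounds a framed Whitney tower of order $4r-1$. This is in particular a twisted tower of that order, so $L$ is trivial in $\mathsf W^\infty_{4r-2}$.
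\end{proof}

\begin{remark}
For a boundary link, result (A) is not needed. Push disjoint Seifert surfaces slightly into $B^4$; every curve on them then bounds an immersed disk in the inner ball. The proof of Theorem~\ref{gropes} thus shows directly that a boundary link whose components have Arf invariant zero bounds framed gropes of every class. This applies to the Bing double of the trefoil, which is the test case for $\Arf_2$ in \cite{CST2}.
\end{remark}

\end{document}
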